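# Sections of Stiefel varieties over arbitrary rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1968 Raynaud asked which projections $\mathrm{GL}_n/\mathrm{GL}_{n-r}\to\mathrm{GL}_n/\mathrm{GL}_{n-l}$ admit sections. We answer this over every commutative ring. In particular, if $R$ is any commutative ring, $P\oplus R\cong R^n$, and the James number $b_r$ divides $n$, then $P$ has a free summand of rank $r-1$. For general $r$ this was known only for $\overline{\mathbb Q}$-algebras. The main step is an unstable splitting, over $\mathbb Z$, of the top cell of a stunted projective space.

## 1. Introduction

Let $V_{n,r}=\mathrm{GL}_n/\mathrm{GL}_{n-r}$ be the smooth affine $\mathbb Z$-scheme with
$$V_{n,r}(R)=\{(A,B)\in \mathrm{Mat}_{n\times r}(R)\times \mathrm{Mat}_{r\times n}(R): BA=1\}.$$
For $l<r$, the projection $V_{n,r}\to V_{n,l}$ keeps the first $l$ columns of $A$ and the first $l$ rows of $B$. Raynaud [Ra] asked when it has a section.

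A point $(A,B)\in V_{n,l}(R)$ determines a module $P=\ker B$ with $P\oplus R^l\cong R^n$, and every such module arises in this way. A lift of the point to $V_{n,r}(R)$ is an injection $R^{r-l}\to P$ together with a retraction. So the following are equivalent for a commutative ring $k$:

* $V_{n,r}\to V_{n,l}$ has a section over $k$;
* the universal module $P_{n,l}=\ker B$ on $(V_{n,l})_k$ has a free summand of rank $r-l$;
* over every commutative $k$-algebra $R$, every $P$ with $P\oplus R^l\cong R^n$ has a free summand of rank $r-l$.

The James (or Atiyah–Todd) number $b_r$ is defined by
$$v_p(b_r)=\max\{s+v_p(s): 1\le s\le (r-1)/(p-1)\}$$
for primes $p\le r$, and $v_p(b_r)=0$ for $p>r$. Thus $b_2=2$, $b_3=b_4=24$ and $b_5=2880$.

**Theorem A.** *Let $k$ be a nonzero commutative ring and let $1\le l<r\le n$. The projection $V_{n,r}\to V_{n,l}$ has a section over $k$ if and only if*

1. *$l=1$ and $b_r\mid n$, or*
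2. *$l=n-1$.*

For example, over every commutative ring, every unimodular row of length $24$ is the first row of a right-invertible $4\times24$ matrix.

### Previous results

The topological analogue of Theorem A is due to James [Ja], Atiyah–Todd [AT] and Adams–Walker [AW] for $l=1$, and to Suter [Su] for $l\ge2$. The best algebraic results I know of are the following.

* Raynaud [Ra] proved that $b_r\mid n$ is necessary when $l=1$ and $k$ is a field of characteristic $0$. The case $(l,r)=(1,2)$ and the case $l=n-1$ are classical.
* Gant and Williams [GW1] constructed sections for $l=1$ and $24\mid n$, over $\mathbb Q$ when $r=3$ and over certain fields of characteristic $0$ when $r=4$. For $r=3$ they deduced a section over $\mathbb Z[1/N]$ for an unknown $N$, and suggested that the least such $N$ might be $6$.
* Gant and Williams [GW2] then proved that $b_r\mid n$ is sufficient for $l=1$ and all $r$ over $\overline{\mathbb Q}$.
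* Gant [G] proved nonexistence over all fields for $2\le l\le n-2$, except when $r=l+1$ and $n-l\equiv1\pmod{24}$. The excluded cases follow from Suter's theorem in characteristic $0$ and were left open in positive characteristic.

### What is new

The main new result is the existence of the sections in case (1) **over $\mathbb Z$, for all $r$**. For general $r$ it is new even over $\mathbb Q$ and over finite fields. It shows that $N=1$ works above. We also settle the cases left open in [G], and prove that $b_r\mid n$ is necessary in every characteristic, including the part of $b_r$ at the characteristic.

### Method

The strategy comes from Quigley's computation of motivic Mahowald invariants over general fields [Q]. Stunted projective spaces are stable under base change. So a question about them over an arbitrary base can be squeezed between the same question over an initial base and over an algebraically closed field. We use ring maps
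$$\mathbb Z\longrightarrow k\longrightarrow \overline F,$$
constructing sections at the left end (§§3–6) and obstructing them at the right end (§7).

The proofs in [GW1, GW2] use the motivic Freudenthal theorem [ABH] and calculations of motivic stable stems over fields. We use neither. Since $b_r$ grows exponentially, there is enough room to carry out the usual stable constructions directly in the unstable category over $\mathbb Z$. Duality for $\mathbb P^{r-1}$ costs about $r^2$ suspensions, and the required case of the Adams conjecture costs three more.

## 2. Conventions and quoted results

Write $\mathcal H(S)$ and $\mathcal H_\bullet(S)$ for the $\infty$-categories of unpointed and pointed motivic spaces over $S$. Our bases are noetherian of finite dimension. Quotients are homotopy cofibres.

Put $G=(\mathbb G_m,1)$ and $T=\mathbb A^1/\mathbb G_m\simeq S^1\wedge G$. Powers of $G$ and $T$ are smash powers. For a vector bundle $E$ on $S$, put $S^E=E/(E\smallsetminus 0)\in\mathcal H_\bullet(S)$. Then $S^{E\oplus F}\simeq S^E\wedge S^F$.

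We use Zariski descent and the following standard facts ([MV, §3]; see also [Ho]).

**(F)** Pullback $f^*$ preserves colimits, smash products and the objects $S^E$. For smooth $f$ it has a left adjoint $f_\#$, which satisfies base change and the projection formula. A Zariski locally trivial affine space bundle $\pi$ is an equivalence. For such $\pi$ we have $\pi_\#\pi^*\simeq\mathrm{id}$, so $\pi^*$ is fully faithful.

**(P) Purity.** For a closed immersion $Z\subset X$ of smooth schemes with normal bundle $N$, there is an equivalence $X/(X\smallsetminus Z)\simeq \mathrm{Th}(N)$. It is natural for transversal maps of pairs.

**(L) Localization.** If $i:Z\to X$ is a closed immersion with open complement $U$, then $A\wedge(X/U)\simeq i_*i^*A$, naturally in $A\in\mathcal H_\bullet(X)$.

We also quote three theorems.

**(R) Affine representability** [AHW]. If $X$ is smooth and affine over $\mathbb Z$, then isomorphism classes of rank $m$ vector bundles on $X$ correspond bijectively to homotopy classes of maps $X\to B\mathrm{GL}_m$ in $\mathcal H(\mathbb Z)$.

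**(SB) Serre splitting and Bass cancellation** [Ba, Ch. IV]. Over a noetherian ring of dimension $d$, a finitely generated projective module of constant rank $>d$ has a free summand of rank one. It is determined up to isomorphism by its class in $K_0$.

**(AT) Atiyah–Todd** [AT]. The coefficients of $x,\dots,x^{r-1}$ in $(x/\log(1+x))^n$ are all integers if and only if $b_r\mid n$.

Finally, $\mathrm{SL}_m(\mathbb Z)$ is generated by elementary matrices. It therefore acts on $T^m=\mathbb A^m/(\mathbb A^m\smallsetminus0)$ by maps homotopic to the identity.

## 3. A relation in $K_0(\mathbb P^{r-1})$

Write $K_0(\mathbb P^{r-1}_{\mathbb Z})=\mathbb Z[x]/(x^r)$, where $L=1+x$ is the class of $\mathcal O(1)$. Let $I=(x)$. For $a\in\mathbb Z$, let $\psi^a$ be the ring endomorphism with $\psi^aL=L^a$. For a prime $p$, put
$$N_p=\sum_{q>0,\ p\nmid q}(\psi^q-1)I .$$
This group is generated by the elements $L^{iq}-L^i$ with $i\in\mathbb Z$, $q>0$ and $p\nmid q$.

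**Proposition 3.1.** *If $r\ge3$ and $b_r\mid n$, then $n(L-1)\in N_p$ for every prime $p$.*

This is a variant of the Adams–Walker calculation. We give a proof because we need a statement in terms of line bundles alone, also at $p=2$.

We use two elementary observations.

* In the basis $x,\dots,x^{r-1}$ of $I$, the operator $\psi^a$ is triangular with diagonal entries $a,\dots,a^{r-1}$.
* For each $e$ we have $L^{p^j}\equiv1\pmod{p^e}$ for large $j$. So the action of $\psi^a$ modulo $p^e$ depends only on $a$ modulo a power of $p$. We call this *continuity*.

Put $y=L+L^{-1}-2=x^2/L$. We treat two situations together.

* **Odd case.** Here $p\le r$ is odd. Put $M=I\otimes\mathbb Z_p$, $z=x$, $d=p-1$ and $b=b_r$. Let $q>0$ be an odd primitive root modulo $p^2$.
* **Even case.** Here $p=2$ and $r=2m+1\ge3$. Put $M=y\mathbb Z_2[y]/(y^{m+1})$, $z=y$, $d=2$, $b=b_{2m+1}$ and $q=3$. Since $L^{-m},\dots,L^m$ is a basis of $\mathbb Z_2[x]/(x^r)$, the module $M$ is exactly the $\psi^{-1}$-invariant part of $I\otimes\mathbb Z_2$.

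**Lemma 3.2.** *In both cases $bM\subset(\psi^q-1)M$.*

*Proof.* The group $D=M/(\psi^q-1)M$ is a finite $p$-group. By continuity and the choice of $q$, every $\psi^a$ with $p\nmid a$ acts trivially on $D$. The elements $\psi^iz$ with $i\ge1$ span $M$. Hence $z$ generates $D$ as a module over $\mathbb Z_p[\varphi]$, where $\varphi=\psi^p$. By triangularity, $\varphi$ is nilpotent on $D$.

Put $t=\log L$, so that $\psi^at=at$. There is a linear map $\delta:M\to\mathbb F_p$ with $\delta(\psi^iz)=i^d$. In the odd case it is the $d$-th derivative with respect to $t$ at $t=0$, reduced modulo $p$; this is well defined because $d<r$. In the even case it is the coefficient of $t^2$, reduced modulo $2$.

The map $\delta$ factors through $D/(p,\varphi)D$, and $\delta(z)=1$. By Nakayama's lemma, any $h\in M$ with $\delta(h)\ne0$ generates $D$ over $\mathbb Z_p[\varphi]$. It suffices to find such an $h$ with $bh\in(\psi^q-1)M$.

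For $w\in1+M$ we have $w^p/\varphi(w)\in1+pM$. Hence, as in Dwork's lemma,
$$\theta(w):=(1-\varphi/p)\log w=\tfrac1p\log\bigl(w^p/\varphi(w)\bigr)\in M .$$
Consider
$$g=\log\frac{e^{t/2}-e^{-t/2}}{t}=\sum_{j\ge1}\frac{B_{2j}}{2j}\,\frac{t^{2j}}{(2j)!},$$
where the $B_{2j}$ are the Bernoulli numbers. The elements
$$u=\exp(bg)=(x/t)^bL^{-b/2},\qquad v=\exp\bigl((\psi^q-1)g\bigr)=\frac1q\sum_{|i|\le (q-1)/2}L^i$$
are $\psi^{-1}$-invariant and $p$-integral. For $u$ this uses (AT) and the fact that $b$ is even. So both lie in $1+M$.

Put $h=\theta(v)$. Then $bh=(\psi^q-1)\theta(u)\in(\psi^q-1)M$. In the odd case, $\delta(h)$ is the reduction of
$$(1-p^{d-1})(q^d-1)B_d/d .$$
This is a unit, because $v_p(q^{p-1}-1)=1$, while $v_p(B_{p-1})=-1$ by the von Staudt–Clausen theorem. In the even case, $\delta(h)$ is the reduction of $(1-2)(9-1)/24=-1/3$, which is also a unit. ∎

*Proof of Proposition 3.1.* The group $C=I/N_p$ is killed by $\prod_{j=1}^{r-1}(q^j-1)$ for every $q>0$ prime to $p$. Letting $q$ run through the primes other than $p$ shows that $C$ is a finite $p$-group. So we may compute it after tensoring with $\mathbb Z_p$.

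If $p>r$, taking $q$ to be a primitive root modulo $p$ shows that $C=0$. If $p\le r$ is odd, apply Lemma 3.2.

Now let $p=2$ and put $m=\lfloor(r-1)/2\rfloor\ge1$. Let $w=\sum_{j\ge1}w_jy^j\in y\mathbb Q_2[[y]]$ be the unique solution of $(\psi^3-1)w=y$. The even case of Lemma 3.2 gives $b_{2j+1}w_i\in\mathbb Z_2$ whenever $i\le j$. Thus $f_0=n\sum_{j\le m}w_jy^j$ lies in $y\mathbb Z_2[y]$, and
$$ny-(\psi^3-1)f_0\equiv c\,y^{m+1}\pmod{y^{m+2}},\qquad c=n(9^{m+1}-1)w_{m+1}.$$
The definition of the James numbers gives $v_2(n)\ge v_2(b_{2m+1})\ge2m+1$. It also gives
$$v_2(b_{2m+3})=\max\{v_2(b_{2m+1}),\ 2m+3+v_2(m+1)\}\le v_2(n)+2+v_2(m+1).$$
Since $v_2(9^{m+1}-1)=3+v_2(m+1)$, we get $c\in2\mathbb Z_2$. Therefore
$$ny-(\psi^3-1)f_0\in(2y^{m+1},y^{m+2})\subset\mathbb Z_2[y].\tag{3.1}$$

Define a $\mathbb Z_2$-linear map $\sigma:y\mathbb Z_2[y]\to C$ on a basis by
$$\sigma(L^i+L^{-i}-2)=L^i-1\qquad(i\ge1).$$
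Then $\sigma(y)=x$ and $\sigma\circ(\psi^3-1)=0$. By continuity, $\psi^{-1}$ acts trivially on $C$. So $\sigma(f+\psi^{-1}f)$ is the class of $f$, for every Laurent polynomial $f$ vanishing at $L=1$.

Taking $f=y^{m+1}$ gives $\sigma(2y^{m+1})=0$, because $2m+2\ge r$. Taking $f=xy^{j-1}$ gives $\sigma(y^j)=0$ for $j\ge m+2$. Applying $\sigma$ to (3.1) now gives $nx=0$ in $C$. ∎

## 4. Comparing sphere bundles unstably

Adams proved his conjecture for line bundles using the fibrewise power maps $M\to M^{\otimes q}$ [Ad]. See [AERY] for a stable motivic version over fields. We need a version over $\mathbb Z$ that uses a bounded number of suspensions.

For $q\in\mathbb Z$, let $\mu_q:G\to G$ be the $q$-th power map. Let $[q]$ be the self-map of $T^3\simeq S^3\wedge G^3$ given by $\mu_q$ on the first factor $G$.

The cyclic permutation of $T^3$ comes from $\mathrm{SL}_3(\mathbb Z)$, and the cyclic permutation of $S^3$ has degree one. So the cyclic permutation of the three factors $G$ in $S^3\wedge G^3$ is homotopic to the identity. Consequently:

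$(*)$ For $j\ge3$, the homotopy class of the self-map of $S^3\wedge G^j$ given by $\mu_q$ on one factor does not depend on the factor.

Let $A,B\in\mathcal H_\bullet(S)$. Precomposition with $[q]$ is an endomorphism $m_q$ of the abelian group $[T^3\wedge A,B]$. This group is a module over
$$\Lambda=\mathbb Z[\epsilon]/(\epsilon^2-1),$$
with $\epsilon$ acting as $m_{-1}$. For $q\ge1$ put $\lambda_q=\sum_{j=0}^{q-1}(-\epsilon)^j\in\Lambda$. The stable form of the next lemma is well known; see [DI].

**Lemma 4.1.** *For $q\ge1$, the operator $m_q$ is multiplication by $\lambda_q$.*

*Proof.* The element
$$\Sigma^3\mathrm{mult}-\Sigma^3\mathrm{pr}_1-\Sigma^3\mathrm{pr}_2\in[\Sigma^3(G\times G),\Sigma^3G]$$
vanishes on $\Sigma^3(G\vee G)$. It therefore factors through a map $\eta:\Sigma^3(G\wedge G)\to\Sigma^3G$. Precomposing with $\Sigma^3(\mu_q,\mathrm{id})$ gives, for every $q\in\mathbb Z$,
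$$\Sigma^3\mu_{q+1}=\Sigma^3\mu_q+\mathrm{id}+\eta\circ\Sigma^3\bigl((\mu_q\wedge1)\Delta\bigr),$$
where $\Delta:G\to G\wedge G$ is the diagonal.

Smash this identity with $G^2$. In the last term, use $(*)$ to move $\mu_q$ to the last factor, where it commutes with $\Delta\wedge1\wedge1$. We get
$$[q+1]=[q]+\mathrm{id}+\gamma\circ[q],$$
with $\gamma$ independent of $q$.

The case $q=1$ shows that precomposition with $\gamma$ is $m_2-2$. Hence $m_{q+1}=1+m_q(m_2-1)$. Since $m_0=0$, the case $q=-1$ gives $m_2-1=-\epsilon$. The lemma follows by induction from $m_1=1$. ∎

Let $M$ be a line bundle and $E'$ a vector bundle on $S$. For $q\ge1$, the map $v\mapsto v^{\otimes q}$ on $M$ induces a map
$$\pi_q:S^{M\oplus E'}\to S^{M^{\otimes q}\oplus E'}.$$

**Lemma 4.2.** *Let $\mathfrak m\subset\Lambda$ be a maximal ideal with $\lambda_q\notin\mathfrak m$. For every $B\in\mathcal H_\bullet(S)$, the map*
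$$\pi_q^*:[T^3\wedge S^{M^{\otimes q}\oplus E'},B]_{\mathfrak m}\to[T^3\wedge S^{M\oplus E'},B]_{\mathfrak m}$$
*is an isomorphism.*

*Proof.* For $U\subset S$ open and $j\ge0$, consider the $\Lambda$-modules
$$h_j(U;E)=\pi_j\mathrm{Map}_{\mathcal H_\bullet(U)}(T^3\wedge S^E|_U,\,B|_U).$$
If $M|_U$ is trivial, then by $(*)$ and Lemma 4.1 the map $\pi_q^*$ on these modules is identified with multiplication by $\lambda_q$. So it is an isomorphism at $\mathfrak m$ for all $j\ge0$.

Zariski descent gives Mayer–Vietoris sequences of $\Lambda$-modules, ending in
$$\cdots\to h_1(U\cap U')\to h_0(U\cup U')\to h_0(U)\oplus h_0(U')\to h_0(U\cap U').$$
Localization is exact. The five lemma and induction on the number of trivializing opens now prove the assertion for all $j\ge0$ simultaneously. ∎

**Proposition 4.3.** *Let $Y$ be a smooth affine $\mathbb Z$-scheme with a point $s:\operatorname{Spec}\mathbb Z\to Y$. Let $E,F$ be vector bundles on $Y$ of the same rank $N>\dim Y$. Suppose that, for every prime $p$, the class $[E]-[F]$ lies in the subgroup of $K_0(Y)$ generated by the elements $[M^{\otimes q}]-[M]$, where $M$ is a line bundle, $q>0$ and $p\nmid q$.*

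*Then there is a map $f:T^3\wedge S^E\to T^3\wedge S^F$ in $\mathcal H_\bullet(Y)$ such that $s^*f$ is an equivalence.*

*Proof.* Put $B=T^3\wedge S^F$ and $W=[T^3\wedge T^N,s^*B]$. For a rank $N$ bundle $E_1$, a trivialization of $s^*E_1$ gives a $\Lambda$-linear restriction map
$$[T^3\wedge S^{E_1},B]\to W.$$
Let $W(E_1)$ be its image.

This submodule does not depend on the trivialization. Indeed, $\mathrm{SL}_N(\mathbb Z)$ acts trivially on $W$. Moreover $E_1$ has a trivial line summand by (SB), so it has an automorphism of determinant $-1$.

The submodule $W(F)$ contains an equivalence, namely the image of $\mathrm{id}_B$. So it suffices to show that $W(E)=W(F)$. We check this at each maximal ideal $\mathfrak m$ of $\Lambda$.

There is a prime $p$ such that $\lambda_q\notin\mathfrak m$ for all $q>0$ prime to $p$. If $\epsilon\equiv-1\pmod{\mathfrak m}$, then $\lambda_q\equiv q$, and we take $p$ to be the characteristic of $\Lambda/\mathfrak m$. Otherwise $\epsilon\equiv1$. Then $\lambda_q\equiv1$ for odd $q$, and we take $p=2$.

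Call the replacement of $M\oplus E'$ by $M^{\otimes q}\oplus E'$, or the reverse replacement, a *move*, where $q>0$ and $p\nmid q$. The map $\pi_q$ induces multiplication by $\lambda_q$ on $W$. So Lemma 4.2 gives
$$W(M\oplus E')_{\mathfrak m}=\lambda_q\,W(M^{\otimes q}\oplus E')_{\mathfrak m}=W(M^{\otimes q}\oplus E')_{\mathfrak m}.$$
Thus moves preserve $W(-)_{\mathfrak m}$.

Every line bundle $M$ is a summand of every rank $N$ bundle $E_1$, by (SB) applied to $E_1\otimes M^{-1}$. So a move can always be chosen to change the $K_0$-class by any prescribed element $\pm([M^{\otimes q}]-[M])$. By hypothesis, finitely many moves turn $E$ into a bundle with the same class as $F$. That bundle is isomorphic to $F$ by (SB). Hence $W(E)_{\mathfrak m}=W(F)_{\mathfrak m}$. ∎

## 5. Splitting the top cell over $\mathbb Z$

Fix $r\ge3$. Let $X=\mathbb P^{r-1}_{\mathbb Z}$, with structure map $a$. Let $o=[1:0:\dots:0]\in X(\mathbb Z)$ and $U=X\smallsetminus o$.

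Call $A\in\mathcal H_\bullet(X)$ *reducible* if the map
$$a_\#A\to a_\#(A\wedge X/U)$$
has a right inverse up to homotopy in $\mathcal H_\bullet(\mathbb Z)$. This notion has two formal properties.

* If $A$ is reducible, so is $T\wedge A$, by the projection formula.
* If $A$ is reducible and $f:A\to B$ is a map such that $o^*f$ is an equivalence, then $B$ is reducible. This holds because $f\wedge X/U$ is an equivalence by (L).

Let $\mathbf P=\mathbb P^{r^2-1}$ be the space of lines in $\mathrm{Mat}_{r\times r}$, and let $H\subset\mathbf P$ be the hyperplane of trace zero matrices. Let $D=X\times X^\vee\subset\mathbf P$ be the Segre variety of rank one matrices. Its normal bundle is $\mathcal N=T_X\boxtimes T_{X^\vee}$, the external tensor product of the tangent bundles. The intersection $D_0=D\cap H$ is the incidence variety. This intersection is transversal, and $D_0$ is smooth over $X$.

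The scheme $Y=D\smallsetminus D_0$ of rank one idempotent matrices is affine, of Krull dimension $2r-1$. The projection $\pi:Y\to X$ is a Zariski locally trivial affine space bundle. The matrix unit $e_{11}$ is a $\mathbb Z$-point of $Y$ over $o$.

The next lemma is a form of Voevodsky's collapse construction [Vo, §2].

**Lemma 5.1.** *There is a reducible $A\in\mathcal H_\bullet(X)$ such that $\pi^*A\simeq S^\nu$, where $\nu$ is a vector bundle on $Y$ with $[\nu]=r^2-r[\pi^*L]$.*

*Proof.* Define
$$A=\mathrm{Th}(\mathcal N)/\mathrm{Th}(\mathcal N|_{D_0}),$$
where both Thom spaces are regarded as objects over $X$ through the first projection.

*Reducibility.* Let $D_o=o\times X^\vee$. Apply (P) to the pairs $(\mathbf P,D)$ and $(H,D_0)$, and to the pairs obtained from these by deleting $D_o$. This identifies $a_\#A\to a_\#(A\wedge X/U)$ with the second map in
$$\mathbf P/H\longrightarrow\mathbf P/\bigl(H\cup(\mathbf P\smallsetminus D)\bigr)\longrightarrow\mathbf P/\bigl(H\cup(\mathbf P\smallsetminus D_o)\bigr).$$
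Here a union means the pushout over the intersection.

The subscheme $D_o$ is a linear subspace of $\mathbf P$ transversal to $H$. Projection away from $D_o$ makes both $H\smallsetminus D_o$ and $\mathbf P\smallsetminus D_o$ vector bundles over $\mathbb P^{r^2-r-1}$. So $H\smallsetminus D_o\to\mathbf P\smallsetminus D_o$ is an equivalence. Hence the displayed composite is an equivalence, and the second map has a right inverse.

*The pullback to $Y$.* The projective bundle $D_Y=Y\times X^\vee$ over $Y$ has a tautological section $\Delta$, given by the projection $Y\to X^\vee$. This section is disjoint from the relative hyperplane $D_{0,Y}=Y\times_XD_0$. We claim that
$$\mathrm{Th}(\mathcal N|_{D_{0,Y}})\to\mathrm{Th}(\mathcal N|_{D_Y\smallsetminus\Delta})$$
is an equivalence in $\mathcal H_\bullet(Y)$.

The claim is local on $Y$. So we may assume that $\pi^*T_X$ is trivial, and choose homogeneous coordinates with $\Delta=[1:0:\dots:0]$ and $D_{0,Y}=\{z_0=0\}$. The opens $\{z_i\ne0\}$ for $i\ge1$ cover $D_Y\smallsetminus\Delta$. Each finite intersection of them is the product of $\mathbb A^1$ with its intersection with $D_{0,Y}$, and $\mathcal N$ is trivial on it. The claim follows by descent.

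Thus $\pi^*A$ is the quotient of the total space of $\mathcal N|_{D_Y}$ by the complement of $\Delta$, where $\Delta$ lies in the zero section. By (P),
$$\pi^*A\simeq S^\nu,\qquad \nu=(\mathcal N\oplus T_{X^\vee})|_Y .$$
The tangent bundle of $\mathbf P$ is trivial on $Y\subset\mathbf P\smallsetminus H\cong\mathbb A^{r^2-1}$. Therefore
$$[\nu]=r^2-1-[\pi^*T_X]=r^2-r[\pi^*L].\qquad∎$$

Embed $X$ in $\mathbb P^{n-1}$ using the first $r$ coordinates.

**Theorem 5.2.** *If $r\ge3$ and $b_r\mid n$, then the collapse map*
$$\mathbb P^{n-1}/(\mathbb P^{n-1}\smallsetminus X)\longrightarrow\mathbb P^{n-1}/(\mathbb P^{n-1}\smallsetminus o)$$
*has a right inverse up to homotopy in $\mathcal H_\bullet(\mathbb Z)$.*

The source is the stunted projective space $\mathbb P^{n-1}/\mathbb P^{n-r-1}$, and the target is its top cell $T^{n-1}$.

*Proof.* The total space of $L^{\oplus(n-r)}$ is the open neighbourhood of $X$ in $\mathbb P^{n-1}$ on which the first $r$ coordinates do not all vanish. By excision, the theorem says that $B=S^{L^{\oplus(n-r)}}$ is reducible.

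We have
$$n\ge b_r\ge3\cdot2^{r-1}\ge r^2+3\ge3r+3 .$$
Hence $N=n-r-3\ge2r>\dim Y$. Put $E=\nu\oplus\mathcal O^{n-r^2-3}$, which has rank $N$. By (SB) we can write $\pi^*L^{\oplus(n-r)}\cong\mathcal O^3\oplus F$, with $F$ of rank $N$. Then
$$[F]-[E]=n([\pi^*L]-1).$$

By Proposition 3.1, the hypothesis of Proposition 4.3 holds. We obtain a map
$$\pi^*(T^{n-r^2}\wedge A)\simeq T^3\wedge S^E\longrightarrow T^3\wedge S^F\simeq\pi^*B$$
whose pullback to $e_{11}$ is an equivalence. Since $\pi^*$ is fully faithful, this map comes from a map $T^{n-r^2}\wedge A\to B$ whose pullback to $o$ is an equivalence. The source is reducible by Lemma 5.1. So $B$ is reducible. ∎

## 6. Construction of the sections

**Theorem 6.1.** *If $r\ge2$ and $b_r\mid n$, then $V_{n,r}\to V_{n,1}$ has a section over $\mathbb Z$.*

*Proof.* Suppose first that $r=2$, so that $n$ is even. Let $\omega$ be the standard symplectic matrix. A section is given by adjoining the column $\omega B^{\mathsf T}$ to $A$ and the row $(\omega A)^{\mathsf T}$ to $B$.

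Now let $r\ge3$. Let $U_{n,j}$ be the scheme of $n\times j$ matrices of rank $j$. The map $V_{n,j}\to U_{n,j}$, $(A,B)\mapsto A$, is an affine space bundle and hence an equivalence.

*Step 1: a section up to homotopy.* We use a variant of the reflection map of James and Williams [Wi]. Let $J$ be the scheme of rank one idempotent $n\times n$ matrices. The map $\mathrm{im}:J\to\mathbb P^{n-1}$ is an affine space bundle. Put $X_r=X$ and $X_1=o$. For $j\in\{1,r\}$, define
$$J_j=J\smallsetminus\mathrm{im}^{-1}(X_j),\qquad O_j=(\mathbb G_m\times J)\cup(\mathbb A^1\times J_j)\subset\mathbb A^1\times J .$$

For $(\lambda,e)\in\mathbb A^1\times J$, consider the matrix $1+(\lambda-1)e$. It is invertible where $\lambda\ne0$, and it has kernel $\mathrm{im}(e)$ where $\lambda=0$. So its first $j$ columns define a morphism $O_j\to U_{n,j}$. This morphism is constant on $1\times J$. With $\bar O_j=O_j/(1\times J)$, we get a commutative square
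$$\begin{array}{ccc}\bar O_r&\xrightarrow{\ \rho_r\ }&U_{n,r}\\ \downarrow&&\downarrow\\ \bar O_1&\xrightarrow{\ \rho_1\ }&U_{n,1}=\mathbb A^n\smallsetminus0 .\end{array}$$

The open cover defining $O_j$ presents $\bar O_j$ as the pushout of
$$G\wedge J_+\longleftarrow G\wedge (J_j)_+\longrightarrow(\mathbb A^1,1)\wedge (J_j)_+\simeq * .$$
Hence
$$\bar O_j\simeq G\wedge\bigl(\mathbb P^{n-1}/(\mathbb P^{n-1}\smallsetminus X_j)\bigr),$$
compatibly for $j=1,r$. By Theorem 5.2, the left vertical map has a homotopy right inverse $\sigma$.

Write points of $\mathbb A^n\smallsetminus0$ as $(\lambda,w)$ with $w\in\mathbb A^{n-1}$. Let $e_w$ be the idempotent matrix whose first column is $(1,-w)$ and whose other columns are zero. Then $c(\lambda,w)=(\lambda,e_w)$ defines a morphism $\mathbb A^n\smallsetminus0\to O_1$, and
$$\rho_1c(\lambda,w)=(\lambda,(1-\lambda)w).$$
The homotopy $(\lambda,(1-t\lambda)w)$ stays in $\mathbb A^n\smallsetminus0$, so $\rho_1c\simeq\mathrm{id}$. Thus $\rho_r\sigma c$ is a homotopy section of $U_{n,r}\to U_{n,1}$. It follows that $V_{n,r}\to V_{n,1}$ has a homotopy section in $\mathcal H(\mathbb Z)$.

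*Step 2: an actual section.* This step is as in [GW1]. The pullback of $P_{n,1}$ to $V_{n,r}$ is $P_{n,r}\oplus\mathcal O^{r-1}$. By Step 1, the classifying map $V_{n,1}\to B\mathrm{GL}_{n-1}$ of $P_{n,1}$ therefore factors, up to homotopy, through the stabilization map $B\mathrm{GL}_{n-r}\to B\mathrm{GL}_{n-1}$.

By (R), $P_{n,1}\cong P'\oplus\mathcal O^{r-1}$ for some vector bundle $P'$. As explained in §1, this gives a section. ∎

## 7. Obstructions in every characteristic

In this section $k$ is an algebraically closed field of any characteristic.

For a motivic space $\mathcal X$ over $k$, put $K(\mathcal X)=[\mathcal X,\mathbb Z\times\mathrm{Gr}]$. This extends $K_0$ of smooth schemes [MV, §4], and it is naturally a special $\lambda$-ring [Ri, Theorem 2.3.1]. So it has commuting Adams operations, which are ring maps, and $\psi^2a\equiv a^2\pmod 2$. Write $\widetilde K$ for the reduced theory, which takes cofibre sequences to exact sequences.

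We use the Thom isomorphism. For a vector bundle $E$ on a smooth scheme $X$, the group $\widetilde K(\mathrm{Th}\,E)$ is free over $K_0(X)$ on the Koszul class $u_E$. These classes are natural and multiplicative. For a line bundle $M$,
$$\psi^qu_M=(1+M^{-1}+\dots+M^{-(q-1)})\,u_M .$$
In particular $\widetilde K(T^N)=\mathbb Z\beta^N$, with $\psi^q\beta^N=q^N\beta^N$. The Thom isomorphism in higher $K$-theory gives $\widetilde K(S^1\wedge T^N)\cong K_1(k)=k^\times$.

### The case $l=1$

The following is the Atiyah–Todd argument, carried out in algebraic $K$-theory. Adams operations are used for a related purpose in [G].

**Proposition 7.1.** *If $V_{n,r}\to V_{n,1}$ has a section over $k$, then $b_r\mid n$.*

*Proof.* Let $X=\mathbb P^{r-1}_k$ and $E=\mathrm{Hom}(\mathcal O(-1),\mathcal O^n)$. Restricting an injective matrix to a line gives a morphism $U_{n,r}\times X\to E\smallsetminus0$ over $X$.

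A section of $V_{n,r}\to V_{n,1}$ gives a homotopy section of $U_{n,r}\to\mathbb A^n\smallsetminus0$. Composing, we get a map $(\mathbb A^n\smallsetminus0)\times X\to E\smallsetminus0$ in $\mathcal H(X)$ whose fibre at $o$ is homotopic to the identity. Its fibrewise unreduced suspension induces a map
$$f:T^n\wedge X_+\to\mathrm{Th}(E).$$
Since $f$ comes from a map over $X$, the homomorphism $f^*$ is $K_0(X)$-linear. We have $f^*u_E=u\beta^n$ for some $u\in K_0(X)$ of rank one.

Write $K_0(X)=\mathbb Z[\xi]/(\xi^r)$ with $1+\xi=[\mathcal O(-1)]$. Applying $\psi^2$ gives
$$2^n\psi^2(u)=(2+\xi)^nu .$$
The element $u_0=(\xi/\log(1+\xi))^n\in\mathbb Q[\xi]/(\xi^r)$ satisfies the same equation. So $u/u_0$ is fixed by $\psi^2$. The eigenvalues of $\psi^2$ are $1,2,\dots,2^{r-1}$, so $u/u_0$ is constant, and hence $u=u_0$. Thus $u_0$ has integer coefficients, and (AT) gives $b_r\mid n$. ∎

### The case $l\ge2$

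In topology, a vector product gives a multiplication on a sphere, an idea going back to Eckmann [Ec]. Here is an algebraic version.

**Lemma 7.2.** *Suppose that $V_{n,3}\to V_{n,2}$ has a section over $k$. Put $N=n+1$ and $Q=V_{N,1}$. Let $e\in Q(k)$ be given by the first basis vector and its dual. Then there is a morphism*
$$\mu:Q\times Q\to\mathbb A^N\smallsetminus0$$
*whose restrictions to $Q\times e$ and $e\times Q$ are equivalences.*

*Proof.* Write a point of $Q\times Q$ as $((u,u^*),(v,v^*))$, where $u^*u=v^*v=1$. Write $u=(u_0,u')$ and $v=(v_0,v')$, with $u',v'\in\mathbb A^n$. Put
$$f=v^*u,\qquad w=v_0u'-u_0v' .$$

At each point of the affine scheme $M=\{f=0\}$, the vectors $u$ and $v$ are linearly independent. Define two closed subschemes of $M$:

* $Z$ is given by $u_0=v_0=0$;
* $Z'$ is given by the $2\times2$ minors of the matrix $(u',v')$.

They are disjoint. Also $w$ is nowhere zero on $M\smallsetminus Z$, because $(0,w)=v_0u-u_0v$.

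Choose $g\in\mathcal O(M)$ with $g|_Z=1$ and $g|_{Z'}=0$. On the affine open $M_g$, the matrix $(u',v')$ has rank two everywhere, so it has a left inverse. The assumed section then gives a vector $z\in\mathcal O(M_g)^n$ such that $u',v',z$ are independent at each point of $M_g$. After multiplying $z$ by a power of $g$, we may extend it to an element of $g\,\mathcal O(M)^n$. Lift this element to $\mathcal O(Q\times Q)^n$, and set
$$\mu=(f,\ w+z).$$

We check that $\mu$ has no zero. A zero would lie on $M$. At a point of $M$ with $g\ne0$, the vector $w$ lies in the span of $u',v'$ and $z$ does not. At a point of $M$ with $g=0$, we have $z=0$ and $w\ne0$. In both cases $w+z\neq0$.

The intersections of $M$ with $Q\times e$ and with $e\times Q$ lie in $Z'$, where $z=0$. So on each of these two copies of $Q$, the formula $(f,w+tz)$ is a homotopy in $\mathbb A^N\smallsetminus0$ between $\mu$ and $(f,w)$.

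On $Q\times e$ we have $(f,w)=(u_0,u')$. This is the standard equivalence $Q\to\mathbb A^N\smallsetminus0$. On $e\times Q$ we have $(f,w)=(v_0^*,-v')$. This is the standard equivalence composed with an automorphism of $Q$, namely the one that exchanges $v_0$ and $v_0^*$ and negates all other coordinates. ∎

The next lemma is the Adams–Atiyah argument [AA]. For the motivic Hopf invariant one problem in characteristic different from two, see [BCQ].

**Lemma 7.3.** *If $N\ge5$, there is no morphism $\mu$ as in Lemma 7.2.*

*Proof.* Suppose that $\mu$ exists. We perform the Hopf construction in simplicial presheaves. Let $CQ$ be the unreduced simplicial cone on $Q$. Let $D_+$ and $D_-$ be two cones on $\mathbb A^N\smallsetminus0$, and let $B=D_+\cup D_-\simeq T^N$ be their union along the base. Put
$$Q*Q=(CQ\times Q)\cup(Q\times CQ)\simeq\Sigma(Q\wedge Q)\simeq\mathbb A^{2N}\smallsetminus0 .$$
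The map $\mu$ extends along the cone coordinates to a map $h:Q*Q\to B$. It sends $CQ\times Q$ to $D_+$ and $Q\times CQ$ to $D_-$. Let $W=B\cup_h(CQ\times CQ)$. Then
$$W/B=(CQ/Q)\wedge(CQ/Q)\simeq T^{2N}.$$

There is an exact sequence
$$k^\times\to\widetilde K(T^{2N})\to\widetilde K(W)\to\widetilde K(T^N)\to\widetilde K(\mathbb A^{2N}\smallsetminus0)=0 .$$
The first map is zero, because $k^\times$ is divisible. So $\widetilde K(W)$ is free on a lift $a$ of $\beta^N$ and the image $b$ of $\beta^{2N}$.

We claim that $a^2=\pm b$. Since $D_\pm$ is contractible, $a$ lifts to $a_\pm\in\widetilde K(W/D_\pm)$. The relative product $a_-a_+\in\widetilde K(W/B)$ maps to $a^2$.

The pullback of $a_-$ to $(CQ\times CQ)/(Q\times CQ)\simeq CQ/Q$ is a generator. To see this, restrict to $(CQ\times e)/(Q\times e)$. This space maps to $B/D_-$ by the suspension of the equivalence $\mu|_{Q\times e}$. In the same way, $a_+$ pulls back to a generator for the second factor. So $a_-a_+$ is the external product of two generators, which proves the claim.

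Now write
$$\psi^2a=2^Na+mb,\qquad\psi^3a=3^Na+m'b .$$
The integer $m$ is odd, because $\psi^2a\equiv a^2\pmod2$. We also have $\psi^qb=q^{2N}b$. The relation $\psi^2\psi^3a=\psi^3\psi^2a$ gives
$$3^N(3^N-1)m=2^N(2^N-1)m' .$$
Hence $2^N$ divides $3^N-1$. But $v_2(3^N-1)\le v_2(N)+2<N$ for $N\ge5$, a contradiction. ∎

**Proposition 7.4.** *If $2\le l\le n-2$ and $l<r\le n$, then $V_{n,r}\to V_{n,l}$ has no section over $k$.*

*Proof.* Suppose that there is a section. Then every module $P$ over a $k$-algebra $R$ with $P\oplus R^l\cong R^n$ has a free summand of rank one.

Put $n'=n-l+2\ge4$. If $P\oplus R^2\cong R^{n'}$, then $P\oplus R^l\cong R^n$, so $P$ has a free summand of rank one. Hence $V_{n',3}\to V_{n',2}$ has a section. This contradicts Lemmas 7.2 and 7.3, applied with $N=n'+1\ge5$. ∎

## 8. Proof of Theorem A

In case (1), Theorem 6.1 gives a section over $\mathbb Z$, and base change gives one over $k$. In case (2) we have $r=n$. A stably free module of rank one is isomorphic to its determinant and hence is free, so a section exists.

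Conversely, suppose that a section exists over the nonzero ring $k$. Base change it to an algebraic closure of a residue field of $k$. If $l=1$, Proposition 7.1 gives $b_r\mid n$. If $l\ge2$, Proposition 7.4 gives $l=n-1$. ∎

## References

[AA] J. F. Adams, M. F. Atiyah, *K-theory and the Hopf invariant*, Quart. J. Math. 17 (1966).

[ABH] A. Asok, T. Bachmann, M. J. Hopkins, *On $\mathbb P^1$-stabilization in unstable motivic homotopy theory*, arXiv:2306.04631.

[Ad] J. F. Adams, *On the groups J(X), I*, Topology 2 (1963).

[AERY] A. Ananyevskiy, E. Elmanto, O. Röndigs, M. Yakerson, *The motivic Adams conjecture*, preprint, 2023.

[AHW] A. Asok, M. Hoyois, M. Wendt, *Affine representability results in $\mathbb A^1$-homotopy theory, I: vector bundles*, Duke Math. J. 166 (2017).

[AT] M. F. Atiyah, J. A. Todd, *On complex Stiefel manifolds*, Proc. Cambridge Philos. Soc. 56 (1960), 342–353.

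[AW] J. F. Adams, G. Walker, *On complex Stiefel manifolds*, Proc. Cambridge Philos. Soc. 61 (1965).

[Ba] H. Bass, *Algebraic K-theory*, Benjamin, 1968.

[BCQ] W. Balderrama, D. L. Culver, J. D. Quigley, *The motivic lambda algebra and motivic Hopf invariant one problem*, arXiv:2112.07479.

[DI] D. Dugger, D. C. Isaksen, *Motivic Hopf elements and relations*, New York J. Math. 19 (2013).

[Ec] B. Eckmann, *Stetige Lösungen linearer Gleichungssysteme*, Comment. Math. Helv. 15 (1942/43).

[G] S. Gant, *The nonexistence of sections of Stiefel varieties and stably free modules*, arXiv:2509.07263.

[GW1] W. S. Gant, B. Williams, *Free summands of stably free modules*, arXiv:2409.15445.

[GW2] S. Gant, B. Williams, *Motivic homotopy groups of spheres and free summands of stably free modules*, arXiv:2510.10033.

[Ho] M. Hoyois, *The six operations in equivariant motivic homotopy theory*, Adv. Math. 305 (2017).

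[Ja] I. M. James, *Cross-sections of Stiefel manifolds*, Proc. London Math. Soc. (3) 8 (1958).

[MV] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).

[Q] J. D. Quigley, *Motivic Mahowald invariants over general base fields*, arXiv preprint, 2019.

[Ra] M. Raynaud, *Modules projectifs universels*, Invent. Math. 6 (1968).

[Ri] J. Riou, *Algebraic K-theory, $\mathbb A^1$-homotopy and Riemann–Roch theorems*, J. Topol. 3 (2010); arXiv:0907.2710.

[Su] U. Suter, *Die Nicht-Existenz von Schnittflächen komplexer Stiefel-Mannigfaltigkeiten*, Math. Z. 113 (1970).

[Vo] V. Voevodsky, *Motivic cohomology with $\mathbb Z/2$-coefficients*, Publ. Math. IHÉS 98 (2003).

[Wi] B. Williams, *The motivic cohomology of Stiefel varieties*, J. K-Theory 10 (2012).
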